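\documentclass[reqno]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newcommand{\rr}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\lip}{\mathrm{Lip}_0}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\title{Cotype of Lipschitz-free spaces over graphs with an excluded minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is an absolute constant $q<\infty$ such that the Lipschitz-free spaces over $K_h$-minor-free graphs, with arbitrary edge lengths, have cotype $q$ with a constant depending only on $h$. Consequently, the free spaces over a minor-closed class of graphs have uniformly finite cotype if and only if the class omits some graph. The same exponent works for every Riemannian surface of finite genus, with a constant independent of the metric. These results follow from a lifting theorem for Hilbert-valued Lipschitz maps on minor-free graphs.
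\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
For a pointed metric space $M$, let $\lip(M)$ be the space of real Lipschitz functions vanishing at the basepoint. Its canonical predual $\FF(M)$, the closed span of the point evaluations, is the \emph{Lipschitz-free space}, or transportation cost space, over $M$. A Banach space has \emph{cotype $q$ with constant $C$} if all its finite sequences satisfy
\[
\Big(\sum_i\|\sigma_i\|^q\Big)^{1/q}\le C\,\EE\Big\|\sum_i\epsilon_i\sigma_i\Big\|,
\]
where the $\epsilon_i$ are independent random signs. A \emph{weighted graph} is a finite graph with positive edge lengths. A connected weighted graph carries its shortest-path metric.

Our main result says that a purely combinatorial restriction on the graph forces finite cotype, whatever the lengths are.

\begin{theorem}\label{main}
There is an absolute constant $q<\infty$ with the following property. For every $h\in\mathbb N$ there is $C_h<\infty$ such that $\FF(G)$ has cotype $q$ with constant $C_h$ for every connected weighted graph $G$ with no $K_h$ minor.
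\end{theorem}

This gives a complete answer for minor-closed classes. A family of metric spaces is \emph{universal} if, for some $D$, every finite metric space embeds with distortion $D$ into one of its members. We write $\mathcal P_1(M)$ for the Wasserstein-$1$ space over $M$.

\begin{corollary}\label{dichotomy}
Let $\mathcal G$ be a minor-closed class of finite graphs, and let $G$ range over its connected members with all possible edge lengths. The following are equivalent.
\begin{enumerate}
\item[(i)] $\mathcal G$ is not the class of all finite graphs.
\item[(ii)] The spaces $\FF(G)$ have cotype $q$ with a common constant.
\item[(iii)] The spaces $\FF(G)$ do not contain the spaces $\ell_\infty^n$ uniformly.
\item[(iv)] The family of spaces $\mathcal P_1(G)$ is not universal.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{surfaces}
Let $M$ be a nonempty subset of a complete connected Riemannian surface of finite genus. Then $\FF(M)$ and $\lip(M)^*$ have cotype $q$, with a constant depending only on the genus.
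\end{corollary}

We deduce all of these from the following lifting theorem.

\begin{theorem}\label{lifting}
There is an absolute constant $p>2$ with the following property. Let $Y$ be a Euclidean space and let $\Pi:\ell_p^m\to Y$ be linear, with $\Pi(B_{\ell_p^m})\supset B_Y$. If $G$ is a connected weighted graph with no $K_h$ minor, then every $1$-Lipschitz map $g:G\to Y$ equals $\Pi\circ F$ for some $C_h$-Lipschitz map $F:G\to\ell_p^m$, where $C_h$ depends only on $h$.
\end{theorem}

Theorem \ref{main} holds for every $q>2p/(p-2)$. We do not compute $p$, and our method does not give the optimal value of $q$.

\subsection{Background and motivation}
The free space over a tree is an $L^1$-space. The free space over the plane does not even embed into $L^1$, by Naor and Schechtman \cite{NS}; see \cite{GO} for sharp estimates on grids. It is therefore natural to ask which properties of $L^1$ survive in free spaces. Mason \cite{Mason} recently showed that the Dunford--Pettis property survives over every subset of $\rr^d$.

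Finite cotype is the basic local property of this kind. Bourgain \cite{B86} proved that $\FF(\ell_1)$ does not have it, and asked whether $\lip([0,1]^2)^*$ does. Andoni, Naor and Neiman \cite{ANN} discuss this question at length and record it as open. The flat case of Corollary \ref{surfaces} gives a positive answer. The closest earlier theorem in the literature that we know of is due to Dilworth, Kutzarova, Ostrovskii and Speckhofer \cite{DKOS}. They prove that the free spaces over diamond graphs, which have no $K_4$ minor, have cotype $2$. For that family their exponent is better than ours. The classical model for such results is Bourgain's theorem that $L^1/H^1$ has cotype $2$ \cite{B84}.

Corollary \ref{dichotomy} parallels the conjecture of Gupta, Newman, Rabinovich and Sinclair \cite{GNRS} that the metrics of a proper minor-closed class embed uniformly into $L^1$. A proof of its planar case has been announced in \cite{OAI}. An embedding of $M$ into $L^1$ gives no bound on the cotype of $\FF(M)$, as Bourgain's example shows.

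\subsection{Structure and overview}
Section 2 lists the results that we quote, Section 3 contains the proofs, and Section 4 poses some problems.

By convex duality, Theorem \ref{lifting} is a statement about electrical networks with arbitrary conductances. Sections \ref{s:planar}--\ref{s:vector} prove it for planar networks. We write the conductivity as the inverse Hessian of a convex function, and obtain a Littlewood--Paley inequality whose constant is independent of that function. Section \ref{s:trees} shows that networks can be glued along small separators, to any depth, with only a bounded loss. Section \ref{s:peel} removes handles, vortices and apices, so that the graph minor structure theorem applies.

Several ideas are borrowed. The passage to a convex potential is the continuous Maxwell--Cremona correspondence; see \cite{BCLR} for its use in the study of harmonic functions on planar graphs. We smooth the potential by a logarithmic Laplace transform, whose self-concordance was exploited by Bubeck and Eldan \cite{BE}. Our square function is modelled on Dorronsoro's \cite{Dor}, and our use of uniform smoothness on Pisier's martingale inequality \cite{Pisier}. Lemma \ref{peel} is a linear version of the peeling method of Lee and Sidiropoulos \cite{LS}, and uses extension by averaging as in Lee and Naor \cite{LN}.

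\section{Some results from the literature}

\noindent\textbf{Notation.} All spaces are real. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $a\approx b$ if also $b\lesssim a$. Subscripts show any further dependence. For symmetric matrices these symbols refer to the order of quadratic forms. For an oriented edge $e=uv$ we put $\Delta_ef=f(u)-f(v)$.

The \emph{torso} of a bag in a tree decomposition is the graph induced on the bag, with its intersection with each adjacent bag made into a clique. The \emph{adhesion} is the largest size of such an intersection.

\begin{definition}\label{almost}
A graph $G$ is \emph{$k$-almost embeddable} if, after deleting at most $k$ vertices (\emph{apices}), it is a union $G_0\cup G_1\cup\dots\cup G_j$ with $j\le k$ and the following properties. The graph $G_0$ is drawn on a closed surface of Euler genus at most $k$, and meets $j$ disjoint closed discs $D_1,\dots,D_j$ only in vertices on their boundaries. The graphs $G_1,\dots,G_j$ (\emph{vortices}) are disjoint. The vertices common to $G_i$ and $G_0$ are those on $\partial D_i$, say $v_1,\dots,v_l$ in cyclic order, and $G_i$ has a path decomposition into $l$ bags of size at most $k$, the $a$-th of which contains $v_a$.
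\end{definition}

The first part of the next result is the theorem of Robertson and Seymour \cite{RS}; see \cite[Section 12.6]{Diestel}. For the second part see \cite{JW}.

\begin{proposition}\label{structure}
For every $h$ there is $k$ such that every $K_h$-minor-free graph has a tree decomposition whose torsos are $k$-almost embeddable. For every $k$ there is $k'$ such that no $k$-almost embeddable graph has a $K_{k'}$ minor.
\end{proposition}

The following is the theorem on connected $0$-extensions of \cite{EGK}, combined with the decomposition theorem of \cite{KPR}.

\begin{proposition}\label{retraction}
Let $G=(V,E)$ be a connected weighted graph with no $K_h$ minor and with metric $d$, and let $\emptyset\ne A\subset V$. There is a random map $\pi:V\to A$ which fixes $A$ pointwise, whose fibres induce connected subgraphs, and which satisfies $\EE\,d(\pi u,\pi v)\lesssim_h d(u,v)$ for all $u,v\in V$.
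\end{proposition}

Part (a) below is from \cite{Epp}. Part (b) is standard; see \cite[Chapter 4]{MT}.

\begin{proposition}\label{genus}
\textup{(a)} The treewidth of a connected graph is bounded in terms of its Euler genus and its combinatorial diameter.

\textup{(b)} Every spanning tree of a connected nonplanar graph has a fundamental cycle such that, after the vertices of this cycle are deleted, each component has smaller Euler genus than the original graph.
\end{proposition}

We also need three analytic facts. For the first see \cite[Section 5]{LV}, and for the second \cite{Sch}.

\begin{proposition}\label{logconcave}
There are absolute constants $c,C>0$ such that every log-concave probability density $\varrho$ on $\rr^2$ with barycentre $0$ and identity covariance satisfies $\varrho(\xi)\ge c$ for $|\xi|\le c$, and $\varrho(\xi)\le Ce^{-c|\xi|}$ for all $\xi$.
\end{proposition}

\begin{proposition}\label{signs}
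There is an absolute constant $c>0$ such that for every $n$ there are $m\lesssim n$ and $a_1,\dots,a_m\in\{-1,1\}^n$ with $\sum_j|\ip{a_j}{z}|\ge cm|z|$ for all $z\in\ell_2^n$.
\end{proposition}

\begin{proposition}[\cite{AN}]\label{harmonic}
Let $w$ be a smooth positive lattice-periodic function on $\rr^2$. There is a smooth diffeomorphism $\zeta$ of $\rr^2$ such that $\zeta-\mathrm{id}$ is periodic and $\dv(w\nabla\zeta_i)=0$ for $i=1,2$.
\end{proposition}

In the smooth case the nonvanishing of the Jacobian has a short explanation. The zeros of a nontrivial combination of $d\zeta_1$ and $d\zeta_2$ are isolated and have negative index, by the Hartman--Wintner theorem, whereas the indices on a torus sum to zero.

\section{Proofs of the main results}

\subsection{The lifting constant}
Throughout, $X=\ell_p^m$ with $2\le p\le4$, and $\Pi:X\to Y$ is as in Theorem \ref{lifting}. The exponent $p$ is fixed at the end of Section \ref{s:vector}. No constant will depend on $m$, $Y$ or $\Pi$. We use single bars for the norms of $X$, $X^*$ and $Y$. The derivative $J:X\to X^*$ of $\frac12|\cdot|^2$ is homogeneous and satisfies
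\begin{equation}\label{smooth}
|Ja|=|a|,\qquad |Ja-Jb|\lesssim|a-b|,\qquad 0\le|a+b|^2-|a|^2-2\ip{Ja}{b}\lesssim|b|^2 .
\end{equation}

A \emph{lift} of a $Y$-valued map $g$ is an $X$-valued map $F$ with $\Pi F=g$. For a finite metric space $M$, let $\lambda(M)$ be the least $\lambda$ such that every $1$-Lipschitz $g:M\to Y$ has a $\lambda$-Lipschitz lift. For a graph $G$ with lengths $\ell$, let $\lambda(G,\ell)$ be the maximum of this quantity over the components, and put $\lambda(G)=\sup_\ell\lambda(G,\ell)$. Our aim is to bound $\lambda(G)$ in terms of the excluded minor.

Lifting one edge at a time along a minimum spanning tree shows that $\lambda(M)\le|M|$, and that $\lambda(M)\le1$ if $M\subset\rr$.

\begin{lemma}\label{equiv}
For a finite graph $G=(V,E)$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\lambda(G)\le\lambda$.
\item[(ii)] Every $g:V\to Y$ has a lift with $|\Delta_eF|\le\lambda|\Delta_eg|$ for all $e\in E$.
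\item[(iii)] For all $c\in(0,\infty)^E$, every $g:V\to Y$ has a lift with $\sum_ec_e|\Delta_eF|^2\le\lambda^2\sum_ec_e|\Delta_eg|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (ii) implies (i) and (iii). To get (ii) from (i), take $\ell_e=|\Delta_eg|+\varepsilon$, fix the value of the lift at one vertex of each component, and let $\varepsilon\to0$. Finally, the vectors that dominate $(|\Delta_eF|^2)_e$ for some lift $F$ form a closed convex set. If $(\lambda^2|\Delta_eg|^2)_e$ lies outside it, a strictly separating functional is nonnegative, and a small perturbation of it contradicts (iii).
\end{proof}

\subsection{Planar graphs}\label{s:planar}
Let $\Psi:\rr^2\to\rr$ be smooth, with $H=D^2\Psi$ positive definite and lattice-periodic. Put
\[
Lf=\dv(H^{-1}\nabla f),\qquad \RR_s=(1-sL)^{-1}\ \text{ on }L^2(\rr^2).
\]
For a positive definite matrix $N$ and $v\in\rr^2$, write $|v|_N=\ip{Nv}{v}^{1/2}$. If $v=(v_j)$ is a vector with entries in $X$, $X^*$ or $Y$, then $|v|_N$ denotes the norm of $(|v_j|_N)_j$ in that space. Double bars denote $L^2(\rr^2)$ norms, so that $\|v\|_N^2=\int|v|_N^2$. The parameters $s$ and $t$ always run over the integer powers of $2$.

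The main analytic estimate is the following. Its constant does not depend on $\Psi$.

\begin{proposition}\label{synthesis}
There is an absolute constant $p>2$ such that, for every finitely nonzero family $w_s\in L^2(\rr^2;X)$, the function $F=\sum_ss^{1/2}\RR_sw_s$ satisfies $\|\nabla F\|_{H^{-1}}^2\lesssim\sum_s\|w_s\|^2$.
\end{proposition}

We prove it in Sections \ref{s:geometry}--\ref{s:vector}. First we show how it is used.

\begin{proposition}\label{planar}
Every planar graph $G$ satisfies $\lambda(G)\lesssim1$.
\end{proposition}

\begin{proof}
Let $V$ be a square integrable $X^*$-valued vector field with $\dv V=\Pi^*\sigma$, where $\sigma\in L^2(\rr^2;Y)$. Since $|z|\le|\Pi^*z|$ for $z\in Y$, the dual form of Proposition \ref{synthesis} gives
\[
\sum_ss\|\RR_s\sigma\|^2\le\sum_ss\|\RR_s\dv V\|^2\lesssim\|V\|_H^2 .
\]
As $\sum_ss(1+s\mu)^{-2}\approx\mu^{-1}$ for $\mu>0$, the left side is comparable to $\|(-L)^{-1/2}\sigma\|^2$. Hence
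\begin{equation}\label{dual}
\Big|\int\ip{\sigma}{g}\Big|\lesssim\|V\|_H\|\nabla g\|_{H^{-1}}\qquad\text{for all }g\in W^{1,2}(\rr^2;Y).
\end{equation}

A diffeomorphism with Jacobian matrix $T$ and $\det T>0$ sends a conductivity $a$, a field $V$ and a source $\sigma$ to
\[
TaT^{\mathsf T}/\det T,\qquad TV/\det T,\qquad \sigma/\det T .
\]
It preserves the divergence equation and the quantities $\int\ip\sigma g$, $\|V\|_{a^{-1}}$ and $\|\nabla g\|_a$. Let $w$ be smooth, positive and periodic. The map in Proposition \ref{harmonic} sends $wI$ to a symmetric periodic conductivity $a$ with divergence-free rows. Then $\cof a=D^2\Phi$ for a uniformly convex function $\Phi$. The map $\nabla\Phi$ sends $a$ to $(D^2\Psi)^{-1}$, where $\Psi$ is the Legendre transform of $\Phi$. So \eqref{dual} yields
\begin{equation}\label{dualw}
\Big|\int\ip{\sigma}{g}\Big|^2\lesssim\int\frac{|V|^2}{w}\int w|\nabla g|^2 .
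\end{equation}
For compactly supported $V$ and $g$, periodisation and mollification extend \eqref{dualw} to every measurable $w$ that is bounded above and away from zero.

Now fix conductances $c_e>0$ on $G$ and a $Y$-valued map $g$ on the vertices. Thicken a straight-line drawing of $G$, so that the vertices become disjoint polygons $P_v$ and the edges become disjoint rectangles $R_e$, attached to the polygons along their ends. Extend $g$ to a compactly supported Lipschitz map that is constant on each $P_v$ and affine along each $R_e$. For $e=uv$, choose a square integrable field $\xi_e$ on $P_u\cup R_e\cup P_v$ that is constant and longitudinal on $R_e$, with
\[
\dv\xi_e=|P_u|^{-1}1_{P_u}-|P_v|^{-1}1_{P_v}.
\]
Let $w$ equal $c_e\cdot\mathrm{length}(R_e)/\mathrm{width}(R_e)$ on $R_e$, a large number $K$ on the polygons, and $1/K$ elsewhere. Apply \eqref{dualw} to $\sum_eV_e\xi_e$ and let $K\to\infty$. We obtain
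\[
\Big|\sum_v\ip{\sigma_v}{g(v)}\Big|^2\lesssim\sum_e\frac{|V_e|^2}{c_e}\sum_ec_e|\Delta_eg|^2
\]
for every $X^*$-valued flow $(V_e)$ whose net outflow at each vertex $v$ has the form $\Pi^*\sigma_v$.

By the Hahn--Banach theorem, the functional $(V_e)\mapsto\sum_v\ip{\sigma_v}{g(v)}$ on these flows is represented by vectors $\phi_e\in X$ with $\sum c_e|\phi_e|^2\lesssim\sum c_e|\Delta_eg|^2$. It vanishes on circulations, so $\phi_e=\Delta_eF$ for some $F$. Testing against $\Pi^*$ of a $Y$-valued flow gives $\Pi\Delta_eF=\Delta_eg$. After adding a constant on each component, $F$ is a lift of $g$, and Lemma \ref{equiv} applies.
\end{proof}

\subsection{A convex function at a given scale}\label{s:geometry}
Let $\Phi$ be the Legendre transform of $\Psi$, and put
\[
\Psi_t(y)=t\log\int_{\rr^2}e^{(\ip{\xi}{y}-\Phi(\xi))/t}\,d\xi,\qquad x=\nabla\Psi,\qquad x_t=\nabla\Psi_t,\qquad N=N_t=D^2\Psi_t,\qquad\kappa=\tr(N^{-1}H).
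\]
Both $N$ and $x-x_t$ are smooth and periodic. This justifies the integrations by parts below, and plays no role in the constants.

\begin{lemma}\label{geometry}
There is an absolute constant $\eta_0>0$ such that the following hold.
\begin{enumerate}
\item[(a)] $|x-x_t|_{N^{-1}}\lesssim\sqrt t$.
\item[(b)] $N_{t/2}\approx N_t$, and $\frac12N(y)\le N(y')\le2N(y)$ whenever $|y'-y|_{N(y)}\le\eta_0\sqrt t$.
\item[(c)] $|\nabla\Phi(\xi)-y|_{N(y)}\lesssim\sqrt t$ whenever $|\xi-x_t(y)|_{N(y)^{-1}}\le\eta_0\sqrt t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density proportional to $e^{(\ip\xi y-\Phi(\xi))/t}$ is log-concave, with mode $x(y)$, barycentre $x_t(y)$ and covariance $tN(y)$. Normalise it affinely and apply Proposition \ref{logconcave}. The mode is at bounded distance from the barycentre, which is (a). Squaring the density and renormalising changes its covariance by a bounded factor, so $N_{t/2}\approx N_t$. The third moments are bounded, so $|D^3\Psi_t(v,v',v')|\lesssim t^{-1/2}|v|_N|v'|_N^2$. Integrating this along segments completes (b). Finally, the logarithm of the density is concave and bounded on a fixed ball, so its gradient is bounded on a smaller ball. This is (c).
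\end{proof}

For a vector field $B$, let $|DB|_N$ be the Hilbert--Schmidt norm of $N^{1/2}(DB)N^{-1/2}$.

\begin{lemma}\label{hardy}
For real vector fields $B$ and real functions $\phi$ of class $W^{1,2}$,
\begin{align}
\|B\|_H^2+t\|DB\|_N^2&\approx\|B\|_N^2+t\|DB\|_N^2,\label{H1}\\
\int N_{11}\phi^2\,dy_1&\lesssim\int\big(H_{11}\phi^2+t(\partial_1\phi)^2\big)\,dy_1\quad\text{on each horizontal line},\label{H2}\\
\int\phi^2\kappa\det N&\lesssim\int\big(\phi^2+t|\nabla\phi|_{H^{-1}}^2\big)\det H.\label{H3}
\end{align}
\end{lemma}

\begin{proof}
Write $N-H=D(x_t-x)$, integrate by parts and use Lemma \ref{geometry}(a). This gives
\[
\big|\|B\|_N^2-\|B\|_H^2\big|\lesssim\sqrt t\,\|B\|_N\|DB\|_N,
\]
which implies \eqref{H1}. The same argument on a line proves \eqref{H2}. The rows of $\cof H=(\det H)H^{-1}$ are divergence-free, so
\[
\dv\big((\cof H)(x_t-x)\big)=\kappa\det N-2\det H,\qquad\text{while}\qquad|x_t-x|_{\cof H}^2\lesssim t\kappa\det N .
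\]
Multiply the identity by $\phi^2$, integrate by parts and apply Cauchy--Schwarz to obtain \eqref{H3}.
\end{proof}

Put $\eta=\eta_0/100$. By Lemma \ref{geometry}(b), the usual construction for slowly varying metrics \cite[Section 1.4]{Hor} gives a family of \emph{cells}
\[
Q=\{y:|y-y_Q|_{N_Q}<\eta\sqrt t\},\qquad N_Q=N(y_Q),
\]
whose dilates $30Q$ have bounded overlap. It also gives a partition of unity $0\le\chi_Q\in C_c^\infty(Q)$ with $|\nabla\chi_Q|_{N^{-1}}\lesssim t^{-1/2}$. Write $Q\sim Q'$ if the two cells meet. Each cell meets boundedly many cells of scales $t/2$, $t$ and $2t$, all of comparable shape. Lemma \ref{geometry} and the divergence theorem give
\begin{equation}\label{cell}
\sup_Q|x-x_t(y_Q)|_{N_Q^{-1}}\lesssim\sqrt t,\qquad\int_Q\kappa\lesssim|Q| .
\end{equation}

Lastly, let $\Theta$ be $\Psi$ or $\Phi$. Cauchy--Schwarz along a segment gives
\begin{equation}\label{segment}
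|f(y)-f(y')|^2\le\ip{\nabla\Theta(y)-\nabla\Theta(y')}{y-y'}\int_0^1|\nabla f|^2_{(D^2\Theta)^{-1}}\big(y+\tau(y'-y)\big)\,d\tau .
\end{equation}
Suppose that the first factor is $O(t)$ for all $y,y'$ in a bounded convex set $U$. Integrating over $U\times U$, and writing $\bar f_U$ for the mean, we get
\begin{equation}\label{poincare}
\int_U|f-\bar f_U|^2\lesssim t\int_U|\nabla f|^2_{(D^2\Theta)^{-1}} .
\end{equation}

\subsection{Approximation by slowly varying fields}\label{s:approx}
For a family of vectors $A_Q\in\rr^2$, put
\[
B=\sum_Q\chi_QA_Q,\qquad\delta(A)^2=\sum_{Q\sim Q'}|Q|\,|A_Q-A_{Q'}|_{N_Q}^2 .
\]
Since the $\chi_Q$ sum to one,
\begin{equation}\label{slow}
\sum_Q|Q|\sup_Q\big(|B-A_Q|_N^2+t|DB|_N^2\big)\lesssim\delta(A)^2 .
\end{equation}
For a real function $f$, define
\[
\mathcal E_f(A)=\sum_Q\int\chi_Q|H^{-1}\nabla f-A_Q|_H^2+\delta(A)^2 .
\]

\begin{lemma}\label{jackson}
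For real $f\in W^{2,2}(\rr^2)$ we have $\inf_A\mathcal E_f(A)\lesssim t\|Lf\|^2$.
\end{lemma}

\begin{proof}
Put $\theta=\sqrt t\,\|Lf\|$. Solve $\dv(N^{-1}\nabla f^0)=Lf$ with $\nabla f^0\in L^2$, and let $B^0=N^{-1}\nabla f^0$. By elliptic regularity $B^0\in W^{1,2}$. Since $N$ is a Hessian, the matrix $N\,DB^0$ is symmetric. Therefore
\[
\|DB^0\|_N^2=\int\tr\big((DB^0)^2\big)=\int(\dv B^0)^2=\|Lf\|^2 .
\]
Let $A_Q$ be the mean of $B^0$ on $Q$. The ordinary Poincar\'e inequality on ellipses, \eqref{slow} and \eqref{H1} give
\begin{equation}\label{close}
\delta(A)+\|B-B^0\|_N+\|B-B^0\|_H\lesssim\theta .
\end{equation}
Put $v=B^0-H^{-1}\nabla f$. By \eqref{cell}, \eqref{slow} and \eqref{close}, it suffices to show that $\|v\|_H\lesssim\theta$. The field $v$ is divergence-free, so $v=\nabla^\perp\psi$ for some $\psi$. With $\psi^*=\psi\circ\nabla\Phi$,
\[
\|v\|_H^2=\int|\nabla\psi|_{H^{-1}}^2\det H\,dy=\int|\nabla\psi^*|^2_{(D^2\Phi)^{-1}}\,d\xi .
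\]

\smallskip\noindent\emph{Smoothing the stream function.} Let $E_Q=\{\xi:|\xi-x_t(y_Q)|_{N_Q^{-1}}<10\eta\sqrt t\}$, so that $|E_Q|\approx|Q|\det N_Q$. By Lemma \ref{geometry}(b), $E_Q\subset x_t(30Q)$, so these ellipses have bounded overlap. Also $|E_Q\cap E_{Q'}|\gtrsim|E_Q|$ when $Q\sim Q'$. Let $\psi_Q$ be the mean of $\psi^*$ on $E_Q$. Lemma \ref{geometry}(c) allows us to use \eqref{poincare} on $E_Q$, and we get
\begin{equation}\label{stream}
\sum_Q\int_{E_Q}|\psi^*-\psi_Q|^2\,d\xi+\sum_{Q\sim Q'}|Q|\det N_Q\,|\psi_Q-\psi_{Q'}|^2\lesssim t\|v\|_H^2 .
\end{equation}
Put $\tilde\psi=\sum\chi_Q\psi_Q$ and $\tilde v=\nabla^\perp\tilde\psi$. By \eqref{stream} and \eqref{cell},
\begin{equation}\label{vtilde}
\|\tilde v\|_N+\|\tilde v\|_H\lesssim\|v\|_H .
\end{equation}

For $0\le\tau<1$, the map $\xi_\tau=(1-\tau)x+\tau x_t$ is a diffeomorphism with Jacobian at least $(1-\tau)^2\det H$. By Lemma \ref{geometry}(a), there is an absolute $\tau_0\in[\frac12,1)$ with $|\xi_{\tau_0}-x_t|_{N^{-1}}\le\eta\sqrt t$. Then $\xi_{\tau_0}(Q)\subset E_Q$. By Lemma \ref{geometry}(a) and (c), the first factor in \eqref{segment} for the points $x(y)$ and $\xi_{\tau_0}(y)$ is $O(t)$. Hence
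\[
\int|\psi-\psi^*\circ\xi_{\tau_0}|^2\det H\lesssim t\int_0^{\tau_0}\!\!\int\big(|\nabla\psi^*|^2_{(D^2\Phi)^{-1}}\circ\xi_\tau\big)\det H\,dy\,d\tau\lesssim t\|v\|_H^2 .
\]
The same Jacobian bound and \eqref{stream} give $\int|\psi^*\circ\xi_{\tau_0}-\tilde\psi|^2\det H\lesssim t\|v\|_H^2$. Now \eqref{H3} and \eqref{vtilde} imply
\begin{equation}\label{edge}
\int|\psi-\tilde\psi|^2\kappa\det N\lesssim t\|v\|_H^2 .
\end{equation}

\smallskip\noindent\emph{Estimating $v$.} Gradients are orthogonal to divergence-free fields. So by \eqref{close},
\[
\|v\|_H^2=\int\ip{HB^0}{v}\le\int\ip{HB}{v-\tilde v}+\int\ip{HB}{\tilde v}+C\theta\|v\|_H .
\]
The third derivatives of $\Psi$ cancel in $\operatorname{curl}(HB)$, so $|\operatorname{curl}(HB)|\lesssim\kappa(\det N)^{1/2}|DB|_N$. Integrating by parts and using \eqref{edge}, \eqref{cell} and \eqref{slow}, we bound the first integral on the right by $C\theta\|v\|_H$. For the second, $NB^0$ is a gradient and $H-N=D(x-x_t)$, so
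\[
\int\ip{HB}{\tilde v}=\int\ip{N(B-B^0)}{\tilde v}-\int\ip{x-x_t}{(DB)\tilde v}\lesssim\theta\|\tilde v\|_N .
\]
Together with \eqref{vtilde}, this proves $\|v\|_H\lesssim\theta$.
\end{proof}

From now on $(A_Q)$ is the minimiser of $\mathcal E_f$, and $B_t=\sum\chi_QA_Q$. By \eqref{cell}, \eqref{slow} and \eqref{H1}, the quadratic part of $\mathcal E_f$ is comparable to $\sum|Q||A_Q|_{N_Q}^2$. In the coordinates $\alpha_Q=|Q|^{1/2}N_Q^{1/2}A_Q$, the minimiser therefore solves
\begin{equation}\label{normal}
(\mathsf M\alpha)_Q=-|Q|^{-1/2}N_Q^{-1/2}\int f\,\nabla\chi_Q .
\end{equation}
Here $\mathsf M$ is symmetric, $\mathsf M\approx I$ on $\ell_2$, and each row of $\mathsf M$ has boundedly many nonzero entries. Equation \eqref{normal} defines $B_t$ linearly for all $f\in L^2$. Put
\[
f_Q=\bar f_Q+\ip{A_Q}{x-\bar x_Q},\qquad z_t=\sum_Q\chi_Q(f-f_Q),\qquad\varepsilon_t=\sum_Q(f_Q-f)\nabla\chi_Q .
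\]
For $f\in W^{1,2}$ we then have
\begin{equation}\label{residual}
\nabla f-HB_t=\nabla z_t+\varepsilon_t .
\end{equation}
We collect the errors in one linear operator,
\[
\DD_tf=\Big(t^{-1/2}z_t,\ \ N^{-1/2}\varepsilon_t,\ \ t^{1/2}N^{1/2}(DB_t)N^{-1/2},\ \ (1+\kappa)^{1/2}N^{1/2}(B_{t/2}-B_t)\Big).
\]
All these operators act on $X$-valued functions coordinatewise.

\begin{lemma}\label{twobounds}
\textup{(a)} For real $f\in W^{2,2}$, we have $\|\DD_tf\|+\|\nabla f-HB_t\|_{H^{-1}}\lesssim t^{1/2}\|Lf\|$.

\textup{(b)} There is an absolute $p_1\in(2,4]$ such that, if $2\le p\le p_1$ and $F\in L^2(\rr^2;X)$, then
\[
\|\DD_tF\|+\|(1+\kappa)^{1/2}B_t\|_N\lesssim t^{-1/2}\|F\| .
\]
\end{lemma}

\begin{proof}
(a) Lemma \ref{jackson}, \eqref{cell} and \eqref{slow} bound each of
\[
\|\nabla f-HB_t\|_{H^{-1}}^2,\qquad t\|DB_t\|_N^2,\qquad\sum_Q\int_Q|\nabla(f-f_Q)|^2_{H^{-1}}
\]
by $Ct\|Lf\|^2$. Applying \eqref{poincare} on each cell deals with $z_t$ and $\varepsilon_t$. For $d=B_{t/2}-B_t$, the estimate \eqref{H1} gives $\|d\|_N^2\lesssim t\|Lf\|^2$. Finally,
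\[
\int_Q\kappa|d|_N^2\lesssim\int_Q|d|_N^2+t|Q|\sup_Q|Dd|_N^2 ,
\]
and we sum this using \eqref{slow} at both scales.

(b) For a suitable absolute $c>0$, the operator $I-c\mathsf M$ has norm at most $1-c'$ on $\ell_2(\ell_2^m)$, with $c'>0$ absolute. It has norm $O(1)$ on $\ell_2(\ell_4^m)$, because its rows and columns have boundedly many nonzero entries. By complex interpolation, its norm on $\ell_2(X)$ is at most $1-c'/2$ when $p\le p_1$. So $\mathsf M^{-1}$ is bounded on $\ell_2(X)$, and \eqref{normal} gives $\sum|Q||A_Q|_{N_Q}^2\lesssim t^{-1}\|F\|^2$. The assertion follows from this estimate at scales $t$ and $t/2$, together with \eqref{cell}.
\end{proof}

\subsection{The vector-valued estimate}\label{s:vector}
In a Hilbert space, the increments of $B_t$ could be summed by almost orthogonality. To sum them in $X$, we split each field into two components in a frame adapted to $H$.

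On every horizontal line, let $r=r_t$ be the unique bounded solution of $H_{11}r-t\,\partial_1^2r=H_{12}$. It is smooth and has bounded derivatives. Put
\[
u=(-r,1),\qquad Z=\ip{He_1}{u}=-t\,\partial_1^2r,\qquad\vartheta=\det N/N_{11} .
\]

\begin{lemma}\label{frame}
We have $|u|_N^2+t(\partial_1r)^2\lesssim\vartheta$. Consequently $|ae_1+bu|_N^2\approx N_{11}a^2+\vartheta b^2$ for all $a,b\in\rr$.
\end{lemma}

\begin{proof}
The equation for $r$ and the first assertion are invariant under affine changes of variable that preserve horizontal lines. They are also invariant under adding an affine function to $\Psi$, and under dividing $\Psi$ and $t$ by the same number. So we may work at $y=0$, with $t=1$, $N(0)=I$, $\Psi(0)=0$ and $x(0)=0$. We must show that $|r(0)|+|\partial_1r(0)|\lesssim1$.

By Lemma \ref{geometry}, $\Psi\lesssim1$ on the ball of radius $\eta_0$. For $y=(\tau,0)$ with $\tau>0$, convexity gives $\ip{x(y)}{v}\le\Psi(v)+\ip{x(y)}{y}-\Psi(y)$. Taking $v=\pm\eta_0e_2$, we obtain
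\[
|\partial_2\Psi(\tau,0)|\lesssim1+\int_0^\tau\tau'H_{11}(\tau',0)\,d\tau' .
\]
Let $\phi$ be the positive function with $\phi(0)=1$ that decays at $\pm\infty$ and solves $\phi''=H_{11}(\cdot,0)\phi$ away from $0$. Put $\omega_\pm=|\phi'(0\pm)|$. Multiply the equation for $r$ by $\phi$ and integrate over $(0,\infty)$. This gives
\[
|\partial_1r(0)+\omega_+r(0)|=\Big|\int_0^\infty\phi'(\tau)\,\partial_2\Psi(\tau,0)\,d\tau\Big|\lesssim1+\int_0^\infty\tau\phi''(\tau)\,d\tau=2 .
\]
In the same way $|-\partial_1r(0)+\omega_-r(0)|\lesssim1$. By \eqref{H2} and Lemma \ref{geometry}(b),
\[
\omega_++\omega_-=\int\big(\phi'^2+H_{11}\phi^2\big)\gtrsim\int_{-\eta_0}^{\eta_0}\big(\phi'^2+\phi^2\big)\gtrsim1 .
\]
Thus $(\omega_++\omega_-)|r(0)|\lesssim1$, and both required bounds follow.

The last assertion holds because the $N$-Gram determinant of $e_1$ and $u$ equals $N_{11}\vartheta\gtrsim|e_1|_N^2|u|_N^2$.
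\end{proof}

\begin{lemma}\label{square}
If $2\le p\le p_1$ and $F\in W^{2,2}(\rr^2;X)$, then $\|\nabla F\|_{H^{-1}}^2\lesssim\sum_t\|\DD_tF\|^2$.
\end{lemma}

\begin{proof}
At scale $t$, write $B=B_t=\mu e_1+bu$ with $X$-valued $\mu$ and $b$. Put
\[
\xi=\nabla F-HB,\qquad W=|u|_H^2+t(\partial_1r)^2 ,
\]
and define two potentials,
\[
P_t=\int\Big(H_{11}|\mu|^2+2\ip{J\mu}{\partial_1F-H_{11}\mu}\Big),\qquad
S_t=\int\Big(W|b|^2+2\ip{Jb}{u\cdot\xi}\Big).
\]
The change of frame makes $P_t$ grow as $t$ decreases. We will see that $S_t$ falls by a comparable amount.

\smallskip\noindent\emph{Pointwise bounds.} Primes refer to the scale $t'=t/2$. Put $\rho=r'-r$ and write $B'-B=ae_1+(b'-b)u$. Then
\[
u=u'+\rho e_1,\qquad\mu'-\mu=a+\rho b' .
\]
Define $\beta=|\DD_tF|+|\DD_{t'}F|$, and define $\gamma\ge0$ by
\[
\gamma^2=\Big(t(\partial_1r)^2+t(\partial_1r')^2+(H_{11}+N_{11})\rho^2\Big)\big(|b|^2+|b'|^2\big).
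\]
We use Lemma \ref{frame} at both scales, together with $H\le\kappa N$ and $N'\approx N$. This gives $N_{11}\rho^2\lesssim\vartheta$ and $W\lesssim(1+\kappa)\vartheta$, as well as
\begin{gather}
t^{-1}|z_{t'}|^2+|\varepsilon_{t'}|_{N^{-1}}^2+(1+\kappa)\big(N_{11}|a|^2+\vartheta|b'-b|^2\big)\lesssim\beta^2,\label{pw1}\\
t\big(|\partial_ub|^2+|\partial_{u'}b'|^2\big)+\frac{t\vartheta}{N_{11}}\big(|\partial_1b|^2+|\partial_1b'|^2\big)\lesssim\beta^2,\label{pw2}\\
(H_{11}+N_{11})|\mu'-\mu|^2+t\big(|\partial_1\mu|^2+|\partial_1\mu'|^2+|\partial_1a|^2\big)\lesssim\beta^2+\gamma^2.\label{pw3}
\end{gather}
For the derivatives in \eqref{pw3}, note that $\partial_1B=(\partial_1\mu-b\,\partial_1r)e_1+(\partial_1b)u$ and $t|\partial_1B|_N^2\lesssim N_{11}\beta^2$. The same computation applies to $B'$ and $B'-B$.

\smallskip\noindent\emph{The first potential.} We have $\partial_1F-H_{11}\mu'=\xi_1'+Z'b'$. With $I=J\mu'-J\mu$, it follows that
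\[
P_{t'}-P_t=\int H_{11}\big(|\mu'|^2-|\mu|^2-2\ip{J\mu}{\mu'-\mu}\big)+2\int\ip{I}{\xi_1'+Z'b'} .
\]
By \eqref{smooth} and \eqref{pw3}, the first integral is $O(\|\beta\|^2+\|\gamma\|^2)$, and $N_{11}|I|^2+t|\partial_1I|^2\lesssim\beta^2+\gamma^2$. By \eqref{residual} and $Z'=-t'\partial_1^2r'$, the second integral equals
\[
\int\Big(-\ip{\partial_1I}{z_{t'}}+\ip{I}{(\varepsilon_{t'})_1}+t'\,\partial_1r'\,\big(\ip{\partial_1I}{b'}+\ip{I}{\partial_1b'}\big)\Big).
\]
Each term is $O(\beta^2+\gamma^2)$. For the last one, use $t(\partial_1r')^2\lesssim\vartheta$ and \eqref{pw2}. Hence
\begin{equation}\label{first}
P_{t'}-P_t\lesssim\|\beta\|^2+\|\gamma\|^2 .
\end{equation}

\smallskip\noindent\emph{The second potential.} Expanding $|u|_H^2=|u'+\rho e_1|_H^2$ and using the equation for $r'$, we find
\[
W'-W=-\Gamma+2t'\partial_1(\rho\,\partial_1r'),\qquad\text{where}\qquad\Gamma=t'(\partial_1r)^2+H_{11}\rho^2+t'(\partial_1\rho)^2 .
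\]
The first factor in $\gamma^2$ is $O((1+\kappa)\vartheta)$. So by \eqref{pw1} we may replace $|b|$ by $|b'|$ in $\gamma^2$, at the cost of an error $O(\beta^2)$. Apply \eqref{H2} to $\phi=\rho|b'|$, and note that $t\rho^2|\partial_1b'|^2\lesssim\beta^2$. We obtain
\begin{equation}\label{gain}
\|\gamma\|^2\lesssim\int\Gamma|b'|^2+\|\beta\|^2 .
\end{equation}

Put $\Theta=(Jb')u'-(Jb)u$. Since $u\cdot(\xi'-\xi)=-Za-|u|_H^2(b'-b)$, we have
\begin{align*}
S_{t'}-S_t={}&\int(W'-W)|b'|^2+\int\Big(W\big(|b'|^2-|b|^2\big)-2|u|_H^2\ip{Jb}{b'-b}\Big)\\
&-2\int Z\ip{Jb}{a}+2\int\ip{\Theta}{\xi'} .
\end{align*}
We estimate these four integrals in turn.

The first equals $-\int\Gamma|b'|^2-2t'\int\rho\,\partial_1r'\,\partial_1|b'|^2$, and $t|\rho||\partial_1r'||b'||\partial_1b'|\lesssim\beta\gamma$.

By \eqref{smooth}, the integrand of the second is
\[
2t(\partial_1r)^2\ip{Jb}{b'-b}+O(W|b'-b|^2)=O(\beta\gamma+\beta^2).
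\]

For the third, $\int Z\ip{Jb}{a}=t\int\partial_1r\,\partial_1\ip{Jb}{a}$, and
\[
t|\partial_1r|\big(|\partial_1b||a|+|b||\partial_1a|\big)\lesssim\beta^2+\gamma\big(\beta+\sqrt t\,|\partial_1r||b'-b|\big)\lesssim\beta^2+\beta\gamma .
\]
Here we used the identity $\partial_1(B'-B)=\big(\partial_1a-(b'-b)\partial_1r\big)e_1+\partial_1(b'-b)\,u$.

For the fourth, $\Theta=(Jb'-Jb)u'-\rho(Jb)e_1$, so $|\Theta|_N\lesssim\beta+\gamma$. Moreover $\dv((Jb)u)=\partial_u(Jb)-(Jb)\partial_1r$, and similarly at scale $t'$. So $\sqrt t\,|\dv\Theta|\lesssim\beta+\gamma$. By \eqref{residual},
\[
\int\ip{\Theta}{\xi'}=\int\big(\ip{\Theta}{\varepsilon_{t'}}-\ip{\dv\Theta}{z_{t'}}\big)\lesssim\|\beta\|^2+\|\beta\|\|\gamma\| .
\]

Combining these estimates with \eqref{gain}, we find absolute constants $c,C>0$ with
\begin{equation}\label{second}
S_{t'}-S_t\le-c\|\gamma\|^2+C\|\beta\|^2 .
\end{equation}

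\smallskip\noindent\emph{Conclusion.} By \eqref{first} and \eqref{second}, there is an absolute $K\ge3$ such that each halving of $t$ increases $P_t+KS_t$ by at most $C\|\beta\|^2$. Put
\[
U_t=\int\big(H_{11}|\mu|^2+W|b|^2\big),\qquad\text{so that}\qquad\|B_t\|_H^2\lesssim U_t\lesssim\|(1+\kappa)^{1/2}B_t\|_N^2 .
\]
Since $\partial_1F-H_{11}\mu=\xi_1+Zb$ and $Z^2\le H_{11}W$, Cauchy--Schwarz gives
\[
\tfrac12U_t-CU_t^{1/2}\|\xi\|_{H^{-1}}\le P_t+KS_t\lesssim U_t+U_t^{1/2}\|\xi\|_{H^{-1}} .
\]
As $t\to\infty$, Lemma \ref{twobounds}(b) shows that $U_t\to0$ while $\|\xi\|_{H^{-1}}$ stays bounded. So $P_t+KS_t\to0$. Telescoping gives $P_t+KS_t\lesssim\sum_s\|\DD_sF\|^2$ for all $t$, and hence
\[
\|B_t\|_H^2\lesssim\sum_s\|\DD_sF\|^2+\|\nabla F-HB_t\|_{H^{-1}}^2 .
\]
As $t\to0$, the last term tends to zero by Lemma \ref{twobounds}(a), applied to each coordinate. The lemma follows.
\end{proof}

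\begin{proof}[Proof of Proposition \ref{synthesis}]
The resolvent $\RR_s$ is a positivity-preserving contraction of $L^2$, so it is a contraction of $L^2(\rr^2;X)$. It maps into $W^{2,2}$, and $\|L\RR_s\|\le1/s$ on $L^2$. By Lemma \ref{twobounds}, the operator $s^{1/2}\DD_t\RR_s$ has norm $O((t/s)^{1/2})$ when $p=2$, and norm $O((s/t)^{1/2})$ when $2\le p\le p_1$.

We now fix $p$ by $\frac1p=\frac34\cdot\frac12+\frac14\cdot\frac1{p_1}$. By interpolation, the norm for this $p$ is $O(\min\{t/s,s/t\}^{1/4})$. Young's convolution inequality gives $\sum_t\|\DD_tF\|^2\lesssim\sum_s\|w_s\|^2$, and Lemma \ref{square} completes the proof.
\end{proof}

\subsection{Gluing along small separators}\label{s:trees}
A tree decomposition can be arbitrarily deep, so we cannot afford to lose a constant factor at each gluing. The next lemma avoids this loss. For a Euclidean space $V$ and $a=(a_j)\in V\otimes X$, let $|a|$ be the norm of $(|a_j|_V)_j$ in $X$.

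\begin{lemma}\label{martingale}
Attach to each node $\nu$ of a finite rooted tree a Euclidean space $V_\nu$, of dimension at most $k$ at inner nodes and at most $1$ at leaves. For each inner node $\nu$, let $\iota_\nu:V_\nu\to\bigoplus_{\nu'}V_{\nu'}$ be a linear isometric embedding, where $\nu'$ runs over the children of $\nu$. Suppose that $a_\nu,d_\nu\in V_\nu\otimes X$, that $a_{\mathrm{root}}=0$, and that at every inner node
\[
(a_{\nu'})_{\nu'}=\iota_\nu a_\nu+(d_{\nu'})_{\nu'},\qquad\iota_\nu^*(d_{\nu'})_{\nu'}=0 .
\]
Then $\sum_{\nu\text{ a leaf}}|a_\nu|^2\lesssim_k\sum_\nu|d_\nu|^2$.
\end{lemma}

\begin{proof}
We use induction on $k$. If $k=0$, then $a_\nu=d_\nu$ at every leaf other than the root, and there is nothing to prove.

Let $k\ge1$. Working down from the root, choose unit vectors $e_\nu\in V_\nu$ and numbers $\theta_\nu\ge0$ such that $\iota_\nu e_\nu=(\theta_{\nu'}e_{\nu'})_{\nu'}$. When $V_\nu=0$ we take $e_\nu=0$, and we take $\theta_\nu=0$ whenever $e_\nu$ or the vector at its parent is zero. Then $\sum_{\nu'}\theta_{\nu'}^2\le1$. Write $a_\nu=e_\nu\otimes\mu_\nu+b_\nu$ with $b_\nu\in e_\nu^\perp\otimes X$, and put $z_{\nu'}=\mu_{\nu'}-\theta_{\nu'}\mu_\nu$. We have
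\[
(b_{\nu'}+e_{\nu'}\otimes z_{\nu'})_{\nu'}=\iota_\nu b_\nu+(d_{\nu'})_{\nu'} .
\]
Both terms on the right are orthogonal to $\iota_\nu e_\nu$, so $\sum_{\nu'}\theta_{\nu'}z_{\nu'}=0$. By \eqref{smooth},
\[
\sum_{\nu'}|\mu_{\nu'}|^2\le|\mu_\nu|^2+C\sum_{\nu'}|z_{\nu'}|^2 .
\]
Summing over the inner nodes gives $\sum_{\text{leaves}}|a_\nu|^2\lesssim\sum_\nu|z_\nu|^2$.

Now replace every $V_\nu$ by $e_\nu^\perp$, with value $b_\nu$. Beside each child $\nu'$, add a new leaf with space $\rr e_{\nu'}$ and value $e_{\nu'}\otimes z_{\nu'}$. The first display shows that the new tree satisfies the hypotheses for $k-1$, with each $d_{\nu'}$ split into its two orthogonal components. By induction, $\sum|z_\nu|^2\lesssim_k\sum|d_\nu|^2$.
\end{proof}

\begin{proposition}\label{gluing}
If $G$ has a tree decomposition of adhesion at most $k$ in which every torso has $\lambda\le\Lambda$, then $\lambda(G)\lesssim_k\Lambda$. In particular, $\lambda(G)\lesssim_k1$ if $G$ has treewidth at most $k$.
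\end{proposition}

\begin{proof}
We verify Lemma \ref{equiv}(iii). Fix conductances $c$ and a map $g$, and root the decomposition. For a node $\nu$ with bag $U_\nu$, let $S_\nu$ be the intersection of $U_\nu$ with the parent bag, with $S_{\mathrm{root}}=\emptyset$. Assign each edge to the highest node whose bag contains both its ends. Working up from the leaves, define quadratic forms on functions on $U_\nu$ and $S_\nu$ by
\[
T_\nu(f)=\sum_{e\text{ assigned to }\nu}c_e|\Delta_ef|^2+\sum_{\nu'}Q_{\nu'}(f|_{S_{\nu'}}),\qquad Q_\nu(a)=\min\{T_\nu(f):f|_{S_\nu}=a\}.
\]
By the star--mesh transformation, $Q_\nu$ is the energy of a network on $S_\nu$ with nonnegative conductances. So $T_\nu$ is the energy of such a network on the torso. Let $\mathsf H_\nu$ be a linear operator extending each $a$ to a minimiser, and put $g_\nu=g|_{U_\nu}-\mathsf H_\nu(g|_{S_\nu})$. Then $T_\nu(g)=Q_\nu(g|_{S_\nu})+T_\nu(g_\nu)$. Summing over $\nu$ gives
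\[
\sum_\nu T_\nu(g_\nu)=\sum_ec_e|\Delta_eg|^2 .
\]

By Lemma \ref{equiv}(ii), $g_\nu$ has a lift $F_\nu$ with $|\Delta_eF_\nu|\le\Lambda|\Delta_eg_\nu|$ on every edge of the torso. Since $g_\nu$ vanishes on the clique $S_\nu$, the lift is constant there, with value in $\ker\Pi$. So we may assume that $F_\nu=0$ on $S_\nu$. Working down from the root, define $F=\mathsf H_\nu(F|_{S_\nu})+F_\nu$ on $U_\nu$. Then $F$ is a lift of $g$.

Add each edge $e$ to the tree as a leaf below the node to which it is assigned, with space $\rr$ and norm $c_e^{1/2}|\cdot|$. Give each original node $\nu$ the space $\rr^{S_\nu}/\ker Q_\nu$, with norm $Q_\nu^{1/2}$. Applying $\mathsf H_\nu$ and then restricting to the children defines an isometric embedding $\iota_\nu$. The restrictions of $F_\nu$ are orthogonal to its range, because $F_\nu$ vanishes on $S_\nu$. So Lemma \ref{martingale} applies, with the values $a$ given by $F$ and the increments $d$ given by the $F_\nu$.

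Since $p\ge2$, Minkowski's inequality bounds the sum of $|d|^2$ over the children of $\nu$ by the $X$-valued energy of $F_\nu$ on the torso. This is at most $\Lambda^2T_\nu(g_\nu)$. Hence $\sum_ec_e|\Delta_eF|^2\lesssim_k\Lambda^2\sum_ec_e|\Delta_eg|^2$.

The last assertion follows because a graph on at most $k+1$ vertices has $\lambda\le k+1$.
\end{proof}

\subsection{Handles, vortices and apices}\label{s:peel}
For a map $\pi$ as in Proposition \ref{retraction}, let $G_\pi$ be the graph on $A$ obtained by contracting its fibres.

\begin{lemma}\label{peel}
Let $(G,\ell)$ be a connected weighted graph with no $K_h$ minor and with metric $d$. Let $A$ be a nonempty set of vertices. Then
\[
\lambda(G,\ell)\lesssim_h1+\lambda(A,d)+\lambda(G-A,\ell)\qquad\text{and}\qquad\lambda(A,d)\lesssim_h\max_\pi\lambda(G_\pi).
\]
\end{lemma}

\begin{proof}
All constants in this proof may depend on $h$. The formula $\mathrm{Ext}\,f=\EE(f\circ\pi)$ extends vector-valued maps from $A$ to $G$. It commutes with linear maps, and it increases Lipschitz constants by a bounded factor.

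Let $g:G\to Y$ be $1$-Lipschitz, and put $\Lambda=1+\lambda(A,d)+\lambda(G-A,\ell)$. Lifting $g|_A$ and extending gives an $O(\Lambda)$-Lipschitz lift of $\mathrm{Ext}(g|_A)$. It remains to lift $g'=g-\mathrm{Ext}(g|_A)$. This map is $O(1)$-Lipschitz and satisfies $|g'|\lesssim\rho$, where $\rho=d(\cdot,A)$.

Fix a component of $G-A$, with its own path metric $d'\ge d$. Let $\mathcal N$ be a maximal subset of it such that $d'(v,v')\ge\frac14(\rho(v)+\rho(v'))$ for distinct $v,v'\in\mathcal N$. By maximality, every $v$ in the component has a point $v'\in\mathcal N$ with $d'(v,v')\le\rho(v)$.

Let $F_0$ be an $O(\Lambda)$-Lipschitz lift of $g'$ on the component. Let $F_1$ be any lift of $g'$ on $\mathcal N$ with $|F_1|\le|g'|$. The separation of $\mathcal N$ makes $F_1$ an $O(1)$-Lipschitz map. The map $F_1-F_0$ on $\mathcal N$ takes values in $\ker\Pi$. Extend it to the component by Proposition \ref{retraction}, and add $F_0$. The result is an $O(\Lambda)$-Lipschitz lift $F$ of $g'$ that agrees with $F_1$ on $\mathcal N$. Consequently $|F|\lesssim\Lambda\rho$.

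Do this on every component, and put $F=0$ on $A$. The bound $|F|\lesssim\Lambda\rho$ controls the edges that enter $A$. This proves the first inequality.

For the second, let $g:A\to Y$ be $1$-Lipschitz, and lift it to $F_\pi$ on each $G_\pi$ as in Lemma \ref{equiv}(ii). For every edge $vv'$ of $G$ we have $|F_\pi(\pi v)-F_\pi(\pi v')|\le\lambda(G_\pi)\,d(\pi v,\pi v')$. Taking expectations and summing along shortest paths shows that $\EE F_\pi$ is a lift with the required Lipschitz constant.
\end{proof}

\begin{proposition}\label{torsos}
Every $k$-almost embeddable graph $G$ satisfies $\lambda(G)\lesssim_k1$.
\end{proposition}

\begin{proof}
By Proposition \ref{structure}, Lemma \ref{peel} applies to all connected subgraphs of $G$, with constants depending only on $k$. We always apply it one component at a time.

\smallskip\noindent\emph{Handles.} Suppose first that there are no apices or vortices. We use induction on the Euler genus, starting from Proposition \ref{planar}. Let $(G,\ell)$ be connected and nonplanar, and apply Proposition \ref{genus}(b) to a shortest-path tree. This gives two shortest paths $P_1$ and $P_2$ from the root such that every component of $G-P_1-P_2$ has smaller Euler genus. The path $P_1$ is isometric to a subset of $\rr$. So is $P_2\setminus P_1$, in the metric of its component of $G-P_1$. Two applications of the first inequality of Lemma \ref{peel} complete the inductive step.

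\smallskip\noindent\emph{Vortices.} Next suppose only that there are no apices, and let $A$ be the set of all vertices of the vortices. Then $G-A$ has Euler genus at most $k$. By Lemma \ref{peel} and Proposition \ref{gluing}, it suffices to bound the treewidth of the graphs $G_\pi$.

Each fibre of $\pi$ contains exactly one vertex of $A$, so only edges of $G_0$ are contracted. Thus $G_\pi$ is contained in the union of the vortices and a graph $G_0'$ drawn on the same surface, all of whose vertices lie on the circles $\partial D_i$ in their original order. Add to $G_0'$ edges between consecutive vertices on each circle. Add also a new vertex in each $D_i$, joined to all the vertices on $\partial D_i$. Every component of the resulting graph has diameter at most $3k$, so its treewidth is bounded by Proposition \ref{genus}(a).

In a tree decomposition of this graph, replace each boundary vertex $v_a$ by the $a$-th bag of its vortex. A vortex vertex belongs to the bags of a path of consecutive boundary vertices. So we obtain a tree decomposition of a graph containing $G_\pi$, and the bags grow by a factor of at most $k$.

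\smallskip\noindent\emph{Apices.} In general, let $A$ be the set of apices in a given component. If it is nonempty then $\lambda(A,d)\le k$, and one more application of Lemma \ref{peel} finishes the proof.
\end{proof}

\subsection{Proofs of the theorems and corollaries}

\begin{proof}[Proof of Theorem \ref{lifting}]
Take the tree decomposition given by Proposition \ref{structure}. Intersections of adjacent bags are cliques in the torsos, so its adhesion is less than $k'$. Propositions \ref{torsos} and \ref{gluing} now give $\lambda(G)\lesssim_h1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Regard the elements of $\FF(G)$ as functions on the vertices with sum zero. Let $\sigma_1,\dots,\sigma_n\in\FF(G)$, and choose $1$-Lipschitz functions $f_i$ with $\ip{f_i}{\sigma_i}=\|\sigma_i\|$. The map $g=n^{-1/2}(f_i)_i$ into $\ell_2^n$ is $1$-Lipschitz. With $a_j=(a_{ji})_i$ and $c$ as in Proposition \ref{signs}, define $\Pi:\ell_p^m\to\ell_2^n$ by
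\[
\Pi\xi=c^{-1}m^{1/p-1}\sum_j\xi_ja_j .
\]
H\"older's inequality gives $|\Pi^*z|\ge|z|$, so $\Pi$ satisfies the hypothesis of Theorem \ref{lifting}. Let $F=(F_j)$ be the resulting lift. Each $F_j$ is $C_h$-Lipschitz, and so
\[
n^{-1/2}\sum_i\|\sigma_i\|=c^{-1}m^{1/p-1}\sum_j\Big\langle F_j,\sum_ia_{ji}\sigma_i\Big\rangle\lesssim_hn^{1/p}\cdot\frac1m\sum_j\Big\|\sum_ia_{ji}\sigma_i\Big\| .
\]
Replace $\sigma_i$ by $\epsilon_i\sigma_i$ and average over the signs. We obtain
\[
\sum_i\|\sigma_i\|\lesssim_hn^{1/2+1/p}\,\EE\Big\|\sum_i\epsilon_i\sigma_i\Big\| .
\]
Order the vectors by decreasing norm and apply this to the first $l$ of them. Removing terms does not increase the expectation, so
\[
\|\sigma_l\|\lesssim_hl^{1/p-1/2}\,\EE\Big\|\sum_{i\le n}\epsilon_i\sigma_i\Big\|\qquad(1\le l\le n).
\]
This gives cotype $q$ for any fixed $q>2p/(p-2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
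A proper minor-closed class excludes some $K_h$. So (i) implies (ii) by Theorem \ref{main}, and (ii) plainly implies (iii).

Suppose that (ii) holds. By Minkowski's inequality, the $\ell_1$-sum of all the spaces $\FF(G)$ has cotype $q$. A Banach space of finite cotype is not universal, by Ribe's theorem; see \cite{ANN}. Since $\mathcal P_1(G)$ embeds isometrically into $\FF(G)$, we get (iv).

If (i) fails, every finite metric space occurs as some $G$. As $G$ embeds isometrically into $\mathcal P_1(G)$, condition (iv) fails. By Godefroy and Kalton \cite{GK}, $\FF(\ell_\infty^n)$ contains $\ell_\infty^n$ isometrically. Approximating a basis of this subspace by finitely supported elements shows that (iii) fails too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surfaces}]
Take a finite subset of $M$ containing the basepoint, and join each pair of its points by a minimising geodesic. Two such geodesics meet in finitely many points and arcs. Their union is therefore a finite weighted graph drawn on the surface, and it contains the finite set isometrically. This graph excludes a complete minor whose size depends only on the genus.

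The free space over a subset is isometrically a subspace of the free space over the whole space. So Theorem \ref{main} gives the cotype inequality for all finitely supported elements of $\FF(M)$, and these are dense. By local reflexivity, it also holds in $\FF(M)^{**}=\lip(M)^*$.
\end{proof}

\section{Open problems}

The exponent in Theorem \ref{main} is limited only by the interpolation steps in Lemma \ref{twobounds} and Proposition \ref{synthesis}. The results of Sections \ref{s:trees} and \ref{s:peel} work for every finite $p\ge2$, with constants depending on $p$.

\begin{problem}
Do the free spaces over $K_h$-minor-free weighted graphs have cotype $2$, with a constant depending only on $h$? Does Theorem \ref{lifting} hold for $p=\infty$?
\end{problem}

Our constant $C_h$ inherits the very large bounds of the structure theorem.

\begin{problem}
What is the order of growth of the best constant $C_h$ in Theorem \ref{main}? Is it at most polylogarithmic in $h$?
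\end{problem}

\end{document}
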